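\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Sharp Range of Commutator Estimates for\\ the Dirichlet-to-Neumann Map in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all exponents for which the commutator of the Dirichlet-to-Neumann map is bounded from $W^{1,q}\times L^p$ to $L^r$ for symmetric elliptic systems in Lipschitz domains. The estimates come from a form of Dahlberg's bilinear estimate that needs no smoothness of the coefficients. The counterexamples also show that, in each dimension $d\ge4$, the Agmon--Miranda maximum principle fails for such systems and the known range for the $L^p$ Dirichlet problem is optimal.
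\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain, and let $\Lambda$ be the Dirichlet-to-Neumann map of an $m\times m$ system $\LL=-\dv(A\nabla)$. Write $[\Lambda,g]f=\Lambda(gf)-g\Lambda f$. We study the inequality
\begin{equation}\label{main}
\|[\Lambda,g]f\|_{L^r(\pO)}\le C\|g\|_{W^{1,q}(\pO)}\|f\|_{L^p(\pO)},\qquad \frac1r=\frac1p+\frac1q,
\end{equation}
for Lipschitz functions $f:\pO\to\R^m$ and $g:\pO\to\R$. Here $1\le p,r\le\infty$, $1<q\le\infty$, and $C$ is independent of $f$ and $g$. The coefficients $A=(a_{ij}^{\alpha\beta})$ are always real and measurable, and for some $\mu>0$,
\begin{equation}\label{ell}
A\xi\cdot\xi\ge\mu|\xi|^2,\qquad |A\xi|\le\mu^{-1}|\xi|\qquad\text{for }\xi\in\R^{d\times m}.
\end{equation}
The \emph{solution with data $f$} is the function $u\in H^1(\Omega;\R^m)$ with $\LL u=0$ and trace $f$. Thus $\av{\Lambda f,\varphi}=\int_\Omega A\nabla u\cdot\nabla\varphi$ for $\varphi\in H^1(\Omega;\R^m)$.

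For symmetric ($A^*=A$) and H\"older continuous $A$, Shen \cite{S13} proved \eqref{main} at $(p,q,r)=(2,\infty,2)$. He also proved it at $(\infty,2,2)$, with $\|u\|_{L^\infty(\Omega)}$ in place of $\|f\|_{L^\infty(\pO)}$. Our first theorem gives the exact range for this class. Put
\[
p_d=\frac{2(d-1)}{d-3}\quad\text{for }d\ge4,\qquad p_2=p_3=\infty .
\]

\begin{thm}\label{T1}
The estimate \eqref{main} holds for every $m$, every bounded Lipschitz domain in $\R^d$, and every symmetric H\"older continuous $A$ satisfying \eqref{ell}, if and only if
\[
2\le p\le p_d\quad\text{and}\quad 2\le r'\le p_d .
\]
If only $m=1$ is allowed, the same is true with $\infty$ in place of $p_d$.
\end{thm}

The positive part is a consequence of a result for rough coefficients. Let $\delta(X)=\dist(X,\pO)$, let $\Gamma(x)$ be a nontangential cone at $x\in\pO$, and set
\[
N(F)(x)=\sup_{X\in\Gamma(x)}\Big(\fint_{B(X,\delta(X)/2)}|F|^2\Big)^{1/2},\qquad
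S(u)(x)=\Big(\int_{\Gamma(x)}|\nabla u|^2\delta^{2-d}\Big)^{1/2}.
\]
For $p<\infty$ let $\|u\|_{(p)}=\|N(u)+S(u)\|_{L^p(\pO)}$. Let $\|u\|_{(\infty)}$ be $\|u\|_{L^\infty(\Omega)}$ plus the square root of the Carleson norm of $|\nabla u|^2\delta\,dX$. We say that $\LL$ satisfies $(D)_p$, respectively $(R)_p$, if all solutions with Lipschitz data obey
\[
\|u\|_{(p)}\le C\|f\|_{L^p(\pO)},\quad\text{respectively}\quad \|N(\nabla u)\|_{L^p(\pO)}\le C\|f\|_{W^{1,p}(\pO)}.
\]

\begin{thm}\label{T2}
Let $A$ satisfy \eqref{ell}, and let $\LL$ and $\LL^*$ each satisfy $(R)_a$ for some $a\in(1,\infty)$. Let $1<p,q,r'\le\infty$. If $\LL$ satisfies $(D)_p$ and $\LL^*$ satisfies $(D)_{r'}$, then \eqref{main} holds.
\end{thm}

For a single equation these conditions are also necessary.

\begin{thm}\label{T3}
Let $m=1$, $d\ge3$, $1<r\le p<\infty$, and let $A$ satisfy \eqref{ell}. Then \eqref{main} holds if and only if $\LL$ satisfies $(R)_r$ and $\LL^*$ satisfies $(R)_{p'}$.
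\end{thm}

The upper limit in Theorem \ref{T1} is forced by the following examples.

\begin{thm}\label{T4}
Let $d\ge4$. In each of the two cases below there are a constant symmetric $A$ satisfying \eqref{ell}, a bounded Lipschitz domain, and a solution $u$ with Lipschitz data such that $N(u)\notin L^p(\pO)$. Moreover, \eqref{main} fails for this $p$ and all $q,r$.
\begin{enumerate}
\item[(i)] $p=\infty$ and any $m\ge2$.
\item[(ii)] Any $p\in(p_d,\infty)$ and $m=\binom{d+k-2}{k-1}$, where $k=\lfloor d/2\rfloor$.
\end{enumerate}
\end{thm}

\begin{remark}
The $L^2$ estimates for the Laplacian are due to Kenig, Lin and Shen \cite{KLS}. After \cite{S13}, $L^2$ estimates were obtained for the Stokes system by Xu, Zhao and Zhou \cite{XZZ}. Hofmann and Zhang \cite{HZ} obtained them in the half-space for $t$-independent scalar operators close to real symmetric ones. Ter Elst and Ouhabaz \cite{EO1,EO2} proved $L^p$ bounds for scalar operators with H\"older coefficients in $C^{1+\kappa}$ domains.
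\end{remark}

\begin{remark}
Theorem \ref{T4}(i) disproves the Agmon--Miranda inequality $\|u\|_{L^\infty(\Omega)}\le C\|f\|_{L^\infty(\pO)}$ for all the pairs $(d,m)$ that are listed as open in \cite{S13}. It also shows that $\|u\|_{L^\infty(\Omega)}$ cannot be replaced by $\|f\|_{L^\infty(\pO)}$ in Shen's second estimate. For $d=3$ the inequality is true \cite{DK}. Part (ii) shows that the range $2-\e<p<p_d+\e$, found in \cite{S06} for the Dirichlet problem, is optimal for second-order systems. For polyharmonic equations of high order this was known; see \cite{MNP,KM,PV,S06}. We do not determine the best range for a fixed $m\ge2$ smaller than the one in (ii).
\end{remark}

As in \cite{KLS,S13}, we reduce \eqref{main} to a bilinear estimate of the type introduced by Dahlberg \cite{D}. The versions in \cite{H,S13,HZ} use smoothness or $t$-independence of $A$. In Sections 2 and 3 we use adjoint solutions as test functions instead, together with stopping times in the manner of local $T(b)$ theorems \cite{C}. Theorems \ref{T2} and \ref{T3} are proved in Sections 4 and 5.

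Theorem \ref{T4} is proved in Section 6, in the exterior of a thin cone. This geometry, and the first-order perturbation of the exponent zero behind part (i), go back to Maz'ya, Nazarov and Plamenevskii \cite{MNP}, who applied them to maximum modulus estimates for strongly elliptic systems. What we add in (i) is a real symmetric second-order system for which the perturbation has the bad sign. For (ii) we start from the polyharmonic singularity at the tip of a ray, a problem studied by Kozlov and Maz'ya \cite{KM}, and transfer it to a second-order system by penalizing the curl. Section 7 contains the proof of Theorem \ref{T1}.

We write $n=d-1$, $\av F_E=\fint_EF$, $\Delta(x,\rho)=B(x,\rho)\cap\pO$ and $\Omega(x,\rho)=B(x,\rho)\cap\Omega$. The Hardy--Littlewood maximal operator is $M$.

\section{A bilinear estimate for rough coefficients, Part I}

In this section and the next, $A$ satisfies \eqref{ell} and $\LL^*$ satisfies $(R)_a$. We work in a bi-Lipschitz chart in which a part of $\Omega$ is $U=(-50,50)^n\times(0,50)$, with $\pO$ corresponding to $t=0$. The form of $\LL$ and condition \eqref{ell} are preserved.

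Let $\DD$ be the set of dyadic subcubes of $Q_0=[0,1)^n$. For a dyadic cube $Q$ of side $\ell=\ell(Q)$, let $Q^+$ be its parent, and put
\[
W_Q=Q\times(\ell/2,\ell],\qquad W_Q^*=5Q\times(\ell/4,2\ell].
\]
Write $Q\sim Q'$ if $\overline{W_Q}$ meets $\overline{W_{Q'}}$. Sums over $Q$ run over the cubes with $Q\sim Q'$ for some $Q'\in\DD$. For a function $u$ let
\[
u_Q=\av u_{W_Q},\qquad m_Q(u)=\av{|u|^2}_{W_Q^*}^{1/2},\qquad s_Q(u)=\ell(Q)\,m_Q(\nabla u).
\]
In the chart we take $N(F)(x)=\sup\{m_Q(F):x\in Q,\ \ell(Q)\le2\}$ on $(-20,20)^n$, and $0$ elsewhere. By change of aperture, its $L^a$ norm is controlled by that of the original $N(F)$. Note that
\begin{equation}\label{box}
\int_{Q\times(0,\ell(Q))}|F|\le C\ell(Q)\int_QN(F).
\end{equation}

Fix a smooth partition of unity $\{\chi_Q\}$ such that $\chi_Q$ is supported in the $\ell(Q)/10$-neighborhood of $W_Q$ and $|\nabla\chi_Q|\le C/\ell(Q)$. For a sequence $c=(c_Q)$ put
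\[
\tilde c=\sum c_Q\chi_Q,\qquad o_Q(c)=\max_{Q'\sim Q}|c_Q-c_{Q'}|.
\]
Then $|\tilde c-c_Q|+\ell(Q)|\nabla\tilde c|\le Co_Q(c)$ on $W_Q$. Define $\tilde u$ in the same way from the averages of $u$ over all Whitney boxes in $U$. Poincar\'e's inequality gives
\begin{equation}\label{poin}
o_Q\big((u_{Q'})\big)+\av{|u-\tilde u|^2}_{W_Q}^{1/2}\le Cs_Q(u).
\end{equation}

Let $u\in H^1(\Omega;\R^m)$ solve $\LL u=0$, and abbreviate $s_Q=s_Q(u)$. For a finitely supported sequence $\xi=(\xi_Q)_{Q\in\DD}$ in $\R^m$ define
\[
D(\xi)=\sum_Q|Q|\,\xi_Q\cdot(u_Q-u_{Q^+}).
\]

Suppose that $w\in H^1(\Omega;\R^m)$, $\LL^*w=0$ and $N(\nabla w)\in L^a$. Test the equation with $\psi(x)(1-2^jt)_+$, let $j\to\infty$, and use \eqref{box}. It follows, as in \cite{KP}, that the conormal derivative of $w$ on $(-20,20)^n$ is a function $k$ with $|k|\le CN(\nabla w)$. We denote the sequence $(c_Q\av k_Q)$ by $c\av k$.

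\begin{lemma}\label{L21}
For such $w$ and every finitely supported scalar sequence $c$ on $\DD$,
\[
\Big|\int\tilde c\,A\nabla u\cdot\nabla w-D(c\av k)\Big|\le C\sum_Q|Q|\,\av{N(\nabla w)}_Q\,s_Q\,o_Q(c).
\]
\end{lemma}

\begin{proof}
The field $E=A^*\nabla w$ is divergence free, so
\[
\int\tilde c\,E\cdot\nabla(u-\tilde u)=-\int E\cdot\big(\nabla\tilde c\otimes(u-\tilde u)\big).
\]
By \eqref{poin} this is an admissible error, and it remains to consider $\int\tilde c\,E\cdot\nabla\tilde u$. Let $\varphi(x,t)=-\int_t^\infty\tilde c\,\partial_s\tilde u\,ds$. The vertical component of $\tilde c\nabla\tilde u-\nabla\varphi$ vanishes. Its horizontal component is
\[
\int_t^\infty\big(\nabla_x\tilde c\otimes\partial_s\tilde u-\partial_s\tilde c\,\nabla_x\tilde u\big)\,ds
=O\Big(\sum_{Q\ni x,\ \ell(Q)\ge t}\frac{s_Q\,o_Q(c)}{\ell(Q)}\Big).
\]
By \eqref{box}, its integral against $E$ is admissible. We are left with $\int E\cdot\nabla\varphi=\int k\cdot\varphi(x,0)\,dx$.

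Fix $x$. Let $I_j$ be the dyadic cube of side $2^{-j}$ containing $x$, and let $y_j=\tilde u(x,2^{-j})$. Then
\[
\varphi(x,0)=\sum_jc_{I_j}(y_{j+1}-y_j)+O\Big(\sum_{Q\ni x}s_Q\,o_Q(c)\Big).
\]
Write $y_j=u_{I_{j-1}}+\eta_j$, where $|\eta_j|\le Cs_{I_j}$. Since $\sum c_{I_j}(\eta_{j+1}-\eta_j)=\sum(c_{I_{j-1}}-c_{I_j})\eta_j$, we obtain
\[
\varphi(x,0)=\sum_{Q\ni x}c_Q(u_Q-u_{Q^+})+O\Big(\sum_{Q\ni x}s_Q\,o_Q(c)\Big).
\]
Integration against $k$ gives the lemma.
\end{proof}

Call a Lipschitz map $P:\overline U\to\R^m$ \emph{adapted} to $R\in\DD$ if $|\nabla P|\le C$ and $P(\cdot,0)$ is supported in $7R$. Let $w_P$ be the solution for $\LL^*$ in $\Omega$ with data $P(\cdot,0)$, extended by zero, and let $k_P$ be its conormal derivative. Put $H_P=1+CM(N(\nabla w_P))$. By $(R)_a$,
\begin{equation}\label{H}
|k_P|\le H_P,\qquad \av{H_P^a}_R^{1/a}\le C_0 .
\end{equation}

\begin{lemma}\label{L22}
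Let $P$ be adapted to $R$. Let $c$ be supported on finitely many cubes $Q\subset R$, all satisfying $\av{H_P}_Q\le\lambda$. Then
\[
\Big|\int\tilde c\,A\nabla u\cdot\nabla P-D(c\av{k_P})\Big|\le C\lambda\sum_Q|Q|\,s_Q\,o_Q(c).
\]
\end{lemma}

\begin{proof}
If $o_Q(c)\ne0$, then $Q\sim Q'$ for some $Q'$ with $c_{Q'}\neq0$, so $\av{N(\nabla w_P)}_Q\le C\lambda$. The trace of $w_P-P$ vanishes. Hence \eqref{box} and Poincar\'e's inequality give $\av{|w_P-P|^2}_{W_Q}^{1/2}\le C\lambda\ell(Q)$ for these $Q$. Since $\LL u=0$,
\[
\Big|\int\tilde c\,A\nabla u\cdot\nabla(w_P-P)\Big|=\Big|\int A\nabla u\cdot\big(\nabla\tilde c\otimes(w_P-P)\big)\Big|\le C\lambda\sum_Q|Q|\,s_Q\,o_Q(c).
\]
Now apply Lemma \ref{L21}.
\end{proof}

The next lemma bounds $D$ itself, one direction at a time. It exploits the fact that $\Lambda^*$ is nonlocal.

\begin{lemma}\label{L23}
For each $R\in\DD$ and each unit vector $e\in\R^m$ there are a map $P$ adapted to $R$ and a function $b$, both independent of $u$, such that $|b|\le H_P$, $\av b_R\cdot e\ge1$, and
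\[
|D(c\av b)|\le C\lambda\sum_Q|Q|\,s_Q\Big\{o_Q(c)+\frac{\ell(Q)}{\ell(R)}|c_Q|\Big\}
\]
for all $c$ as in Lemma \ref{L22}.
\end{lemma}

\begin{proof}
Let $\ell=\ell(R)$ and $\rho(x)=\dist(x,\R^n\setminus R)/(\e\ell)$. Put
\[
\theta=\min(\rho,1),\qquad \eta=\min((\rho-1)_+,1),\qquad P=\ell\theta(x)e,\qquad b=\eta k_P .
\]
Set $J=\ell^{-n-1}\int_\Omega|\nabla w_P|^2$. The indicator of $R$ is not in $H^{1/2}(3R)$. So the trace theorem on $3R\times(0,\ell)$, scaling and Fatou's lemma show that $J\to\infty$ as $\e\to0$, uniformly in $R$ and $e$. On the other hand, the function $(\theta-\eta)(1-t/(\e\ell))_+$ has Dirichlet integral at most $C\ell^{n-1}$, with $C$ independent of $\e$. By ellipticity,
\[
\int b\cdot e=\frac1\ell\int k_P\cdot P-\int(\theta-\eta)k_P\cdot e\ge|R|\,(C^{-1}J-CJ^{1/2}).
\]
Fix $\e$ so small that the right side is at least $|R|$.

Apply Lemma \ref{L22} to $c'_Q=c_Q\av\eta_Q$, and let $\sigma_Q$ denote the expression in braces in the statement. We have $o_Q(c')\le C\sigma_Q$, and $|\widetilde{c'}-c_Q\eta|\le C\sigma_Q$ on $W_Q$. Because $\eta\nabla P=0$, this gives $|\widetilde{c'}\,\nabla P|\le C\sigma_Q$ on $W_Q$. Therefore $|D(c'\av{k_P})|\le C\lambda\sum|Q|s_Q\sigma_Q$. Finally, $|c_Q\av b_Q-c_Q'\av{k_P}_Q|\le C\lambda\sigma_Q$.
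\end{proof}

We refer to $H_P$ as the \emph{majorant} of $b$.

\section{A bilinear estimate for rough coefficients, Part II}

A sequence $\gamma$ on $\DD$ is \emph{Carleson} if $\sum_{Q\subset R}\gamma_Q^2|Q|\le C|R|$ for all $R\in\DD$. Sequences on $\DD$ are extended by zero to other cubes.

\begin{thm}\label{T31}
Let $A$ satisfy \eqref{ell} and let $\LL^*$ satisfy $(R)_a$ for some $a>1$. There is a Carleson sequence $\gamma$ such that
\[
\Big|\int A\nabla u\cdot V\Big|\le C\sum_Q|Q|\,s_Q(u)\big\{s_Q(V)+\gamma_Q|V_Q|\big\}
\]
for every $H^1$ solution of $\LL u=0$ and every $V\in L^2(U;\R^{d\times m})\cap H^1_{loc}$ that vanishes outside $Q_0\times(0,1)$.
\end{thm}

By linearity we may assume that $V=\phi\,\Xi$, where $\phi$ is scalar and $\Xi$ is a fixed matrix of norm one.

A family $\cS\subset\DD$ containing $Q_0$ divides $\DD$ into trees. The tree $\TT(S)$ consists of the cubes $Q$ for which $S$ is the smallest member of $\cS$ containing $Q$. We call $\cS$ \emph{sparse} if its indicator is a Carleson sequence. Every subcube of a cube $R$ lies in the tree of $R$ or in a tree with top inside $R$. Thus, when $\cS$ is sparse, a Carleson condition that holds uniformly on each tree holds on $\DD$.

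Let $d_Qb=\sum_{I^+=Q}(\av b_I-\av b_Q)1_I$. If $\av{|b|}_Q\le\lambda$ on a tree $\TT$, the martingale of $b$ stopped on leaving $\TT$ is bounded by $2^n\lambda$. By orthogonality,
\begin{equation}\label{mart}
\sum_{Q\in\TT,\ Q\subset R}\|d_Qb\|_2^2\le C\lambda^2|R|\qquad\text{for }R\in\TT .
\end{equation}

Suppose that, for each $R$, some proper subcubes are declared \emph{bad for $R$}. To \emph{refine} $\cS$, select each $S\in\cS$, and whenever $R\in\TT(S)$ has been selected, select the maximal cubes of $\TT(S)$ that are bad for $R$. The new tree $\TT'(R)$ lies in $\TT(S)$ and contains no cube that is bad for $R$. Sparseness is preserved in the following two cases.
\begin{enumerate}
\item[(a)] For a fixed $\kappa>0$, the cubes bad for $R$ cover at most $(1-\kappa)|R|$.
\item[(b)] Each tree carries a function $b$ with $\av{|b|}_Q\le\lambda$ on that tree, and $Q$ is bad for $R$ when $|\av b_Q-\av b_R|>\e$.
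\end{enumerate}
In case (a) one sums a geometric series. In case (b) the cubes selected directly from $R$ have total measure at most $\e^{-2}\sum_{Q\in\TT'(R)}\|d_Qb\|_2^2$, and \eqref{mart} applies.

\begin{lemma}\label{L32}
There are a sparse family $\cS$ and a constant $\lambda$ with the following property. To each $S\in\cS$ correspond functions $b_1,\dots,b_m$, given by Lemma \ref{L23} for cubes containing $S$, with majorants $H_1,\dots,H_m$, and a map $P$ adapted to $S$ with $\nabla P=\Xi$ on $5S\times(0,2\ell(S))$, such that
\[
\av{H_P}_Q\le\lambda,\qquad\av{H_i}_Q\le\lambda,\qquad|\av{b_1}_Q\wedge\dots\wedge\av{b_m}_Q|\ge\lambda^{-1}\qquad\text{for }Q\in\TT(S).
\]
\end{lemma}

\begin{proof}
Let $b$ and its majorant $H$ be given by Lemma \ref{L23} for $R$ and $e$. Let $B$ be the union of the maximal cubes $Q\subset R$ with $\av b_Q\cdot e<1/2$. Then $|R|\le\frac12|B|+\int_{R\setminus B}H$, so $|R\setminus B|\ge(2C_0)^{-a'}|R|$ by \eqref{H}. The cubes with $\av H_Q>\lambda_0$ cover at most $C_0|R|/\lambda_0$. Hence, for a fixed large $\lambda_0$, the cubes $Q\subset R$ with
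\begin{equation}\label{bad}
\av b_Q\cdot e<1/2\quad\text{or}\quad\av H_Q>\lambda_0
\end{equation}
satisfy (a).

We choose the $b_i$ by induction, starting from $\cS=\{Q_0\}$. Suppose that each tree carries $b_1,\dots,b_j$, $0\le j<m$, with $\av{H_i}_Q\le\lambda$ and $|\av{b_1}_Q\wedge\dots\wedge\av{b_j}_Q|\ge\lambda^{-1}$. Refine by (b), so that these averages vary by at most $2\e$ on each tree. For each $R$ pick a unit vector $e$ orthogonal to $\av{b_1}_R,\dots,\av{b_j}_R$, and take $b_{j+1}$ from Lemma \ref{L23}. Refine again by \eqref{bad}. On a new tree with top $R$,
\[
|\av{b_1}_R\wedge\dots\wedge\av{b_j}_R\wedge\av{b_{j+1}}_Q|\ge(2\lambda)^{-1}.
\]
If $\e$ is small in terms of $\lambda$ and $\lambda_0$, we may replace $R$ by $Q$ here at the cost of a factor $2$. This completes the induction.

Lastly, for each $R$ obtain an adapted $P$ by cutting off an affine map with gradient $\Xi$. Refine by (a), declaring $Q$ bad when $\av{H_P}_Q>2C_0$.
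\end{proof}

\begin{lemma}\label{L33}
Let $Z$ be a bounded sequence on $\DD$ with values in a Hilbert space. If $|Z_Q-Z_{Q^+}|$ is Carleson, then so is $o_Q(Z)$, $Q\in\DD$.
\end{lemma}

\begin{proof}
Fix $R\in\DD$. The subcubes whose closures meet $\partial R$ have total measure at most $C|R|$. Let $Q$ be any other subcube, and let $Q'\sim Q$. Then $Q'\subset R$, and $|Z_Q-Z_{Q'}|\le\sum|Z_I-Z_{I^+}|$, summed over the dyadic $I$ that contain exactly one of $Q,Q'$. There are at most two such $I$ of each size. Each satisfies $I\subset R$, $\ell(I)\ge\ell(Q)/2$ and $\partial I\cap\overline Q\ne\emptyset$. By the Cauchy inequality,
\[
o_Q(Z)^2\le C\sum_I\big(\ell(I)/\ell(Q)\big)^{1/2}|Z_I-Z_{I^+}|^2,
\]
where $I$ runs over the cubes with these three properties. For fixed $I$, the corresponding $Q$ of side $2^{-j}\ell(I)$ have total measure at most $C2^{-j}|I|$. Multiply by $|Q|$ and sum.
\end{proof}

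\begin{proof}[\bf Proof of Theorem \ref{T31}]
Take $\cS$ from Lemma \ref{L32}. For $Q\in\TT(S)$ define $z_Q\in\R^m$ by
\[
\av{k_P}_Q=\sum_iz_Q^i\av{b_i}_Q .
\]
Let $Z_Q^S=(1,z_Q)$ if $Q\in\TT(S)$, and $Z^S_Q=0$ otherwise. The sequence $Z_Q=(Z_Q^S)_{S\in\cS}$ is bounded in $\ell^2(\cS;\R^{m+1})$. If $Q$ and $Q^+$ lie in the same tree, then
\[
|z_Q-z_{Q^+}|\le C|\av F_Q-\av F_{Q^+}|,\qquad F=(k_P,b_1,\dots,b_m).
\]
By \eqref{mart}, sparseness and Lemma \ref{L33}, the sequence
\[
\gamma_Q=o_Q(Z)+\ell(Q)/\ell(S),\qquad Q\in\TT(S),
\]
is Carleson.

Let $c$ be finitely supported in $\DD$. On each tree apply Lemma \ref{L22} to $c1_{\TT(S)}$, and then Lemma \ref{L23} to $cz^i1_{\TT(S)}$ for $i=1,\dots,m$. For a given $Q$ only boundedly many $S$ have $o_Q(cZ^S)\neq0$, and $o_Q(cZ^S)\le Co_Q(c)+o_Q(Z)|c_Q|$. Summing over $S$, we find
\begin{equation}\label{disc}
\Big|\int\tilde c\,A\nabla u\cdot\Xi\Big|\le C\sum_Q|Q|\,s_Q\{o_Q(c)+\gamma_Q|c_Q|\}.
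\end{equation}

Take $c_Q=\phi_Q$ if $\ell(Q)\ge2^{-j}$, and $c_Q=0$ otherwise. Then $o_Q(c)\le Cs_Q(\phi)$, except when $\ell(Q)$ is $2^{-j}$ or $2^{-j-1}$. The exceptional cubes contribute at most $C\int_{t<2^{1-j}}(|\nabla u|^2+\phi^2)$, which tends to $0$. Also $\tilde c\to\tilde\phi$ in $L^2$. So \eqref{disc} gives the required bound for $\int\tilde\phi\,A\nabla u\cdot\Xi$. By \eqref{poin}, $\int|\nabla u||\phi-\tilde\phi|\le C\sum|Q|s_Q(u)s_Q(\phi)$, and the theorem follows.
\end{proof}

\section{Trilinear estimates and proof of Theorem \ref{T2}}

For a sequence $c$ let $\|c\|_{p,\infty}=\|\sup_Q|c_Q|1_Q\|_{L^p}$. Let $\|c\|_{p,2}=\|(\sum c_Q^21_Q)^{1/2}\|_{L^p}$ for $p<\infty$, and let $\|c\|_{\infty,2}^2$ be the Carleson constant of $c$. If $1\le p_i\le\infty$ and $\sum1/p_i=1$, then
\begin{equation}\label{tent}
\sum_Q|Q|\,|c_Qc'_Qc''_Q|\le C\|c\|_{p_1,2}\|c'\|_{p_2,2}\|c''\|_{p_3,\infty}.
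\end{equation}
For finite $p_1,p_2$ this is H\"older's inequality. If exactly one of them is infinite, combine H\"older's inequality with the tent space duality $\sum|Q||c_Qc_Q'|\le C\|c\|_{\infty,2}\|c'\|_{1,2}$ of \cite{CMS}. If both are infinite, \eqref{tent} is Carleson's lemma.

\begin{lemma}\label{L41}
Let $\LL$ and $\LL^*$ each satisfy $(R)_a$ for some $a>1$, and let $1<p,q,r'\le\infty$ be as in \eqref{main}. If $u$ has data $f$ and $h\in H^1(\Omega;\R^m)$ solves $\LL^*h=0$, then
\[
|\av{[\Lambda,g]f,h}|\le C\|g\|_{W^{1,q}(\pO)}\|u\|_{(p)}\|h\|_{(r')}.
\]
\end{lemma}

\begin{proof}
Let $v$ be a Lipschitz extension of $g$. Since $\LL^*h=0$, we have $\av{\Lambda(gf),h}=\int A\nabla(vu)\cdot\nabla h$. Subtracting $\int A\nabla u\cdot\nabla(vh)$ gives the identity used in \cite{KLS,S13}:
\begin{equation}\label{id}
\av{[\Lambda,g]f,h}=\int_\Omega A^*\nabla h\cdot(\nabla v\otimes u)-\int_\Omega A\nabla u\cdot(\nabla v\otimes h).
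\end{equation}

After a partition of unity, $g$ is supported in $\frac12Q_0$ in some chart. Take $v=\zeta(t)(\varphi_t*g)(x)$. Here $\varphi$ is a mollifier supported in the unit ball, and $\zeta$ is a cutoff equal to $1$ near $0$ and to $0$ for $t\ge1/8$. Put
\[
\alpha_Q=\sup_{W_Q^*}|\nabla v|,\qquad\beta_Q=\ell(Q)\sup_{W_Q^*}|\nabla^2v|.
\]
For $j\ge1$ we have $t^{j-1}\nabla^j(\varphi_t*g)=\psi^j_t*\nabla g$, with $\psi^j\in C_0^\infty$ of mean zero when $j\ge2$. The maximal theorem and the Littlewood--Paley inequality (its Carleson form if $q=\infty$) yield
\[
\|\alpha\|_{q,\infty}+\|\beta\|_{q,2}\le C\|g\|_{W^{1,q}}.
\]
By Theorem \ref{T31}, the last integral in \eqref{id} is at most
\[
C\sum_Q|Q|\,s_Q(u)\big\{s_Q(h)\,\alpha_Q+\beta_Q\,m_Q(h)+\gamma_Q\,\alpha_Qm_Q(h)\big\}.
\]
Apply \eqref{tent} to the three terms, with exponents $(p,r',q)$, $(p,q,r')$ and $(p,\infty,p')$. Since $\|s(u)\|_{p,2}+\|m(u)\|_{p,\infty}\le C\|u\|_{(p)}$, and similarly for $h$, we get the stated bound. For the other integral exchange $(\LL,u,p)$ with $(\LL^*,h,r')$.
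\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
By $(R)_a$, $[\Lambda,g]f$ is an integrable function. Insert $(D)_p$ and $(D)_{r'}$ in Lemma \ref{L41}, and take the supremum over the Lipschitz data of $h$ in the unit ball of $L^{r'}(\pO)$.
\end{proof}

We shall also use the relation
\begin{equation}\label{dual}
\av{[\Lambda,g]f,h}=-\av{[\Lambda^*,g]h,f},
\end{equation}
which turns \eqref{main} for $\LL$ and $(p,q,r)$ into \eqref{main} for $\LL^*$ and $(r',q,p')$.

\section{Proof of Theorem \ref{T3}}

For $m=1$, $(R)_r$ for $\LL$ implies the nontangential estimate in $(D)_{r'}$ for $\LL^*$ \cite{KP,DiK}. The square function estimate then follows from \cite{DJK}; see \cite{KKPT} for nonsymmetric $A$. So Theorem \ref{T2} gives the sufficiency. For the necessity, assume \eqref{main}. By \eqref{dual} it is enough to prove $(R)_r$ for $\LL$.

Let $G$ be the Green function of $\LL$ with a fixed pole. Its conormal derivative is $-\omega$, where $\omega$ is the elliptic measure of $\LL^*$. We use the following classical facts \cite{CFMS,K,KKPT}, in which $\Delta=\Delta(x,\rho)$ is small and $X_\Delta$ is a corkscrew point.
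\begin{itemize}
\item The measure $\omega$ is doubling, and $\sup_{\Omega(x,\rho)}G\approx G(X_\Delta)\approx\rho^{1-n}\omega(\Delta)$.
\item If a solution $u\ge0$ vanishes on $4\Delta$, then $u/G\approx u(X_\Delta)/G(X_\Delta)$ in $\Omega(x,2\rho)$.
\item If a solution with $|u|\le1$ vanishes on $4\Delta$, then the oscillation of $u/G$ on $\Omega(x,s)$ is at most $C(s/\rho)^\alpha/G(X_\Delta)$ for $s\le2\rho$.
\end{itemize}
Also, a nonnegative solution has nonpositive conormal derivative on any open part of $\pO$ where it vanishes.

\medskip\noindent\emph{Step 1.}
Let $f$ and $\chi$ be bump functions at scale $\rho$, with values in $[0,1]$. Take $f$ supported in $6\Delta\setminus4\Delta$ and equal to $1$ on a surface ball of comparable size. Take $\chi$ supported in $5\Delta$ and equal to $1$ on $4\Delta$. Comparing the solutions with data $f$ and $1-\chi$ to $G$, we see that
\[
-\Lambda f\approx\Lambda\chi\approx\rho^{n-1}\omega/\omega(\Delta)\quad\text{on }2\Delta .
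\]
If $g$ is a bump equal to $1$ on $\Delta$ and supported in $2\Delta$, then $[\Lambda,g]f=-g\Lambda f$. Hence \eqref{main} gives $\|\Lambda f\|_{L^r(\Delta)}\le C\rho^{n/r-1}$. This means that $d\omega=k\,d\sigma$ with
\begin{equation}\label{RH}
\av{k^r}_\Delta^{1/r}\le C\av k_\Delta .
\end{equation}

Let $\phi$ be supported in a small ball $\Delta_0=\Delta(x_0,R)$ and have Lipschitz constant at most $1$. With $\chi$ chosen for $\Delta_0$, we have $\Lambda\phi=[\Lambda,\phi]\chi+\phi\Lambda\chi$. By \eqref{main} and \eqref{RH},
\begin{equation}\label{atom}
\|\Lambda\phi\|_{L^r(\pO)}\le CR^{n/r}.
\end{equation}
Let $u$ be the solution with data $\phi$. Dindo\v s and Kirsch \cite[Theorem 1.1 and Section 3]{DiK} proved that, given \eqref{RH}, $(R)_r$ follows from the bound $\|N(\nabla u)\|_{L^1(\pO)}\le CR^n$ for all such $\phi$. They also showed that \eqref{RH} implies this bound on $\pO\setminus8\Delta_0$. Only $8\Delta_0$ remains.

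\medskip\noindent\emph{Step 2.}
Let $y\in8\Delta_0$, $\rho\le R$ and $\Delta=\Delta(y,\rho)$. Choose $J\ge1$ with $2^J\rho\approx R$. Using cutoffs, write $\phi-\phi(y)=\sum_{j=0}^J\phi_j$ with $|\phi_j|\le C2^j\rho$. We arrange that $\phi_0$ is supported in $16\Delta$ with Lipschitz constant $C$, and that $\phi_j=0$ on $2^{j+2}\Delta$ for $j\ge1$. Let $u_j$ be the solution with data $\phi_j$.

For $j\ge1$ the oscillation of $u_j/G$ on $\Omega(y,2\rho)$ is at most $C2^{-j\alpha}/\av k_{2^j\Delta}$. So there is a constant $c$ such that
\[
\Big|\sum_{j\ge1}u_j-cG\Big|\le C\Theta G\quad\text{in }\Omega(y,2\rho),\qquad\Theta=\max_{1\le j\le J}\av k_{2^j\Delta}^{-1}.
\]
It follows that $|\Lambda\phi-\Lambda\phi_0+ck|\le C\Theta k$ on $2\Delta$. Pair this with the bump $g$ of Step 1. The energy estimate gives $|\av{\Lambda\phi_0,g}|\le C\rho^n$, and therefore
\[
|c|\av k_\Delta\le CE,\qquad E=1+\av{|\Lambda\phi|}_{2\Delta}+\Theta\av k_\Delta .
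\]
Consequently $|u-\phi(y)|\le C\rho E$ in $\Omega(y,\rho)$.

On $\Delta$ we have $\Theta\le M_\omega(k^{-1}1_{C\Delta_0})$, where $M_\omega$ is the uncentered maximal operator for $\omega$. Since also $|u|\le CR$ in $\Omega$, Caccioppoli's inequality gives
\[
N(\nabla u)\le C\big\{1+M(\Lambda\phi)+M\big(kM_\omega(k^{-1}1_{C\Delta_0})\big)\big\}\quad\text{on }8\Delta_0 .
\]
Condition \eqref{RH} says exactly that $k^{r-1}\in A_r(\omega)$. Thus
\[
\int M_\omega(k^{-1}1_{C\Delta_0})^rk^{r-1}\,d\omega\le C\int_{C\Delta_0}k^{-1}\,d\omega\le CR^n .
\]
With \eqref{atom} we obtain $\|N(\nabla u)\|_{L^r(8\Delta_0)}\le CR^{n/r}$, which implies the $L^1$ bound.\qed

\section{Thin cones and proof of Theorem \ref{T4}}

In this section functions may be complex valued. Let $B$ be the unit ball of $\R^d$, write $x=(x_1,x')$, and for $\e>0$ put
\[
F_\e=\{|x'|\le\e x_1\},\qquad F_0=\{te_1:t\ge0\},\qquad\Omega_\e=B\setminus F_\e .
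\]
Each $\Omega_\e$ is a Lipschitz domain with connected exterior. We look for solutions that vanish on $F_\e$ and are eigenfunctions of
\[
Tu(x)=u(x/2)
\]
with an eigenvalue of modulus greater than one. The relation $Tu=\tau u$ extends such a solution to $\R^d$.

\begin{lemma}\label{L61}
Let $Y\subset Y_0$ be a compact embedding of Hilbert spaces. Let $X_j$ be Hilbert spaces, and let $T_j:X_j\to X_j$ and $R_j:X_j\to Y$ be linear maps with
\[
\|R_jx\|_Y\le C\|x\|,\qquad\|T_jx\|^2\le C\|x\|\,\|R_jx\|_{Y_0}.
\]
Suppose that $\tau\ne0$ and $\|(T_j-\tau)x_j\|\to0$ for some unit vectors $x_j$. Then, along a subsequence, $T_j$ has eigenvalues $\tau_j\to\tau$.
\end{lemma}

\begin{proof}
On a suitable closed subspace $Y'$ of finite codimension, the ratio $\|y\|_{Y_0}/\|y\|_Y$ is as small as we wish. Projecting onto $R_j^{-1}Y'$, we write $T_j=E_j+K_j$, where $\|E_j\|\le|\tau|/4$ and the $K_j$ have bounded norm and bounded rank. Define
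\[
K_j(z)=K_j(z-E_j)^{-1},\qquad D_j(z)=\det\big((I-K_j(z))|_{\operatorname{ran}K_j}\big).
\]
The $D_j$ are holomorphic and uniformly bounded for $|\tau|/2<|z|\le\infty$, and $D_j(\infty)=1$. Since $z-T_j=(I-K_j(z))(z-E_j)$, their zeros are eigenvalues of $T_j$.

The vectors $y_j=K_jx_j$ satisfy $y_j-(\tau-E_j)x_j\to0$. So their norms stay away from zero, and $(I-K_j(\tau))y_j\to0$. Hence $D_j(\tau)\to0$. The theorems of Montel and Hurwitz finish the proof.
\end{proof}

Let $\EE(w,\varphi)=\int\mathcal A\nabla^kw\cdot\nabla^k\overline\varphi$, with $\mathcal A$ constant and positive definite. Let $X_\e(\EE)$ be the space of $w\in H^k(B)$ that vanish on $F_\e$ and satisfy $\EE(w,\varphi)=0$ for all $\varphi\in H_0^k(\Omega_\e)$. It is invariant under $T$.

\begin{lemma}\label{L62}
Suppose that $w_0\ne0$ solves the equation of $\EE$ in $B\setminus F_0$, that $Tw_0=\tau w_0$ with $\tau\neq0$, and that $w_0$ is a limit in $H^k(B)$ of functions vanishing near $F_0$. Then, for some $\e_j\to0$, $T$ has eigenvalues $\tau_j\to\tau$ on $X_{\e_j}(\EE)$.
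\end{lemma}

\begin{proof}
Take $w_j\to w_0$ and $\e_j\to0$ with $w_j=0$ on $F_{\e_j}$. Choose $\varphi_j\in H^k_0(\Omega_{\e_j})$ so that $w_j+\varphi_j\in X_{\e_j}(\EE)$. Then $\EE(\varphi_j,\varphi_j)=\EE(w_0-w_j,\varphi_j)$, so $\varphi_j\to0$. Thus the $w_j+\varphi_j$ are approximate eigenvectors.

For $w\in X_\e(\EE)$, test with $\chi w$, where $0\le\chi\in C_0^\infty(B)$ equals $1$ on $\frac12B$. This gives $\|Tw\|_{H^k}^2\le C\|w\|_{H^k}\|w\|_{H^{k-1}}$. Apply Lemma \ref{L61} with $Y=H^k(B)$ and $Y_0=H^{k-1}(B)$.
\end{proof}

If $2k\le d-1$, a line has zero $H^k$ capacity, so the lemma applies to constant $w_0$ with $\tau=1$.

\begin{lemma}\label{L63}
Let $d\ge4$, $m=2$, and let $\EE$ be the symmetric form with density
\[
A\nabla u\cdot\nabla\overline u=|\nabla u|^2+8\,|\partial_1u^2-\partial_2u^1|^2 .
\]
For some $\e>0$, $T$ has an eigenvalue of modulus greater than $1$ on $X_\e(\EE)$.
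\end{lemma}

\begin{proof}
\emph{The fundamental solution.} Write $x=(y,z)\in\R^2\times\R^{d-2}$, so that $\LL=-9\Delta_y-\Delta_z+8\nabla_y\dv_y$. Let $\Phi=c_d|x|^{2-d}$ be the fundamental solution of $-\Delta$, and set
\[
\Phi_s(x)=s^2\Phi(sy,z),\qquad W=y\int_{1/3}^1\Phi_s\,\frac{ds}s,\qquad G=\Phi_{1/3}\,e_1+\partial_1W .
\]
From $\widehat{\Phi_s}(\eta,\zeta)=(s^{-2}|\eta|^2+|\zeta|^2)^{-1}$ we get $\widehat W=-8i\eta\,\widehat{\Phi_1}\widehat{\Phi_{1/3}}$. Thus $W$ is a gradient in $y$, and $\LL W=-\Delta W=-8\nabla_y\Phi_{1/3}$. It follows that $\LL G=\delta_0e_1$.

The function $G$ is smooth away from $0$ and homogeneous of degree $2-d$. Put $I=\int_{1/3}^1s^{3-d}ds$. Then $I\ge\log3>1$ and $3^{d-4}=1+(d-4)I$. For $t>0$,
\begin{equation}\label{sign}
G(te_1)=c_d\big\{3^{d-4}-(d-3)I\big\}t^{2-d}e_1=-c_d(I-1)\,t^{2-d}e_1 .
\end{equation}
The negative sign in \eqref{sign} is what drives the example.

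\smallskip\emph{The eigenfunctions.} The form, the cones and the constant $e_1$ are invariant under $(x_2,u^2)\mapsto(-x_2,-u^2)$. We may therefore run the proof of Lemma \ref{L62} among invariant functions. This produces $\e\to0$ and invariant $u\in X_\e(\EE)$ with $Tu=\tau u$ and $\tau\to1$; we omit the index $j$. Normalize so that
\[
\|\nabla u\|_{L^2(B)}=1,\qquad u=ae_1+v,\qquad a\ge0,\qquad\int_Bv=0 .
\]
By self-similarity, $v$ is bounded in $H^1_{loc}(\R^d)$. A weak limit $v_*$ solves $\LL v_*=0$ off $F_0$. As $F_0$ has zero capacity, $v_*$ is a smooth solution in $\R^d$. It satisfies $\nabla v_*(x/2)=2\nabla v_*(x)$, and hence $v_*=0$. Thus $v\to0$ in $L^2_{loc}$.

Caccioppoli's inequality gives $1\le C\|u\|_{L^2(2B)}$, so $a$ stays away from $0$. Since $v=-ae_1$ on $F_\e$, we also have $a\e^{n/2}\to0$.

\smallskip\emph{The sign of $\tau-1$.} Let $\theta$ be smooth and radial, equal to $1$ on $B$, zero off $2B$, and strictly decreasing in between. The function $\rho=\LL((1-\theta)G)$ belongs to $C_0^\infty$ and has integral $e_1$. Put $\chi_0(x)=\theta(x)-\theta(2x)\geq0$. By homogeneity, $2^d\rho(2x)-\rho(x)=\LL(\chi_0G)$. Therefore
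\begin{equation}\label{shift}
(\tau-1)(a+o(1))=\int(Tu-u)\cdot\rho=\EE(u,\chi_0G).
\end{equation}
By \eqref{sign}, $\chi_0G=-\chi e_1+\Psi$, where $\chi=c_d(I-1)|x|^{2-d}\chi_0$ and $\Psi\in C_0^\infty(\R^d\setminus\{0\})$ vanishes on $F_0$.

Let $\zeta$ be a cutoff at scale $\e$ that equals $1$ near $F_\e\cap2B$ and vanishes at distance $C\e$ from $F_0$. Then $|\nabla(\zeta\Psi)|\le C$, and $\zeta\Psi$ is supported in a set of measure $C\e^n$. Hence
\[
a\,\EE(u,\Psi)=a\,\EE(u,\zeta\Psi)=O(a\e^{n/2})=o(1).
\]
Next, $\EE(u,\chi u)=0$, so
\[
-a\,\EE(u,\chi e_1)=\EE(u,\chi v)=\int\chi A\nabla u\cdot\nabla\overline u+o(1).
\]
The last integral is bounded below by a positive constant. Indeed, $\chi>0$ on $\{3/4\le|x|\le3/2\}$, and by self-similarity the Dirichlet integral of $u$ over this annulus is at least $1-2^{2-d}|\tau|^2$. Multiplying \eqref{shift} by $a$, we conclude that $\operatorname{Re}\tau>1$ for small $\e$ in the sequence.
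\end{proof}

We turn to part (ii). From now on $k=\lfloor d/2\rfloor\ge2$, and $u$ takes values in the symmetric tensors of order $k-1$ on $\R^d$. This space has dimension $\binom{d+k-2}{k-1}$. Put $\curl u=(\partial_iu_{jI}-\partial_ju_{iI})$, where $I$ stands for the remaining indices.

\begin{lemma}\label{L64}
Fix $\e>0$. Each $u\in H^1(B)$ that vanishes on $F_\e$ can be written, linearly in $u$, as $u=\nabla^{k-1}w+z$, where $w$ and $z$ vanish on $F_\e$ and
\[
\|w\|_{H^k(B)}\le C\|u\|_{H^1(B)},\qquad\|z\|_{H^1(B)}\le C\|\curl u\|_{L^2(B)} .
\]
\end{lemma}

\begin{proof}
The regularized Poincar\'e operators $\mathcal P,\mathcal P'$ of \cite{CM} map $H^s(B)$ to $H^{s+1}(B)$, and $U=\nabla\mathcal PU+\mathcal P'\curl U$ for vector fields $U$. For a symmetric tensor field $u\in H^s(B)$, apply $\mathcal P$ in the first index. The result is a symmetric tensor field $u'\in H^{s+1}(B)$ of one order less. By the symmetry of $u$,
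\[
\|\curl u'\|_{H^s}\le2\|u-\nabla u'\|_{H^s}\le C\|\curl u\|_{H^{s-1}}.
\]
After $k-1$ steps we reach a scalar $w_1\in H^k(B)$ with $\|u-\nabla^{k-1}w_1\|_{H^1}\le C\|\curl u\|_{L^2}$.

Now $u=0$ on the convex set $F_\e\cap B$. Subtracting from $w_1$ a polynomial of degree at most $k-2$, we may assume that $\|w_1\|_{H^k(F_\e\cap B)}\le C\|\curl u\|_{L^2}$. Let $w$ be $w_1$ minus a bounded linear $H^k$ extension of $w_1|_{F_\e\cap B}$.
\end{proof}

\begin{lemma}\label{L65}
Let $d\ge4$ and $\beta<(d-3)/2$. Let $\EE_j$ be the symmetric form with density $|\nabla u|^2+j\,|\curl u|^2$. For some $\e$ and $j$, $T$ has an eigenvalue of modulus greater than $2^\beta$ on $X_\e(\EE_j)$.
\end{lemma}

\begin{proof}
We first apply Lemma \ref{L62} to $\Delta^k$. If $d$ is odd, then $2k=d-1$ and we take $w_0=1$. If $d$ is even, take
\[
w_0=(|x|-x_1)^{1/2}=\frac1{\pi\sqrt2}\int_0^\infty\log\frac{|x-te_1|}t\,\frac{dt}{\sqrt t}.
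\]
This formula is the real part of $\int_0^\infty\log(1+\zeta/t)\,t^{-1/2}dt=2\pi\sqrt\zeta$ at $\zeta=-x_1+i|x'|$. Since $\Delta^k\log|x|=0$ for $x\neq0$, we have $\Delta^kw_0=0$ off $F_0$. Moreover,
\[
|\nabla^iw_0|\le C|x|^{-1/2}\dist(x,F_0)^{1-i},
\]
and the right side belongs to $L^2(B)$ for $i\le k$. Cutting off near $F_0$ therefore approximates $w_0$ in $H^k(B)$.

In both cases $w_0$ is homogeneous of degree $k-(d-1)/2$. Lemma \ref{L62} gives $\e>0$ and a function $w_*\ne0$, polyharmonic in $\Omega_\e$ and zero on $F_\e$, with eigenvalue as close as we like to $2^{(d-1)/2-k}$. Put $u_*=\nabla^{k-1}w_*$. It is nonzero, because $w_*$ is not a polynomial. We can thus arrange that
\[
Tu_*=\tau u_*,\qquad|\tau|>2^\beta .
\]
Fix this $\e$. We check the hypotheses of Lemma \ref{L61} on the spaces $X_\e(\EE_j)$, normed by $\|u\|_j=\EE_j(u,u)^{1/2}$. These norms dominate the $H^1(B)$ norm, since $u=0$ on $F_\e$.

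Decompose $u\in X_\e(\EE_j)$ by Lemma \ref{L64}, and let $R_ju=(w,\sqrt j\,z)$. These maps are uniformly bounded into $Y=H^k\times H^1$. With $\chi$ as in the proof of Lemma \ref{L62}, use the test function $\varphi=\nabla^{k-1}(\chi w)+\chi z$. It satisfies
\[
|\nabla\varphi-\chi\nabla u|\le C\Big(|z|+\sum_{i<k}|\nabla^iw|\Big),\qquad|\curl\varphi-\chi\curl u|\le C|z| .
\]
So $\EE_j(u,\varphi)=0$ yields $\|Tu\|_j^2\le C\|u\|_j\|R_ju\|_{Y_0}$, where $Y_0=H^{k-1}\times L^2$ and $C$ is independent of $j$.

Choose $\psi_j\in H_0^1(\Omega_\e)$ with $u_*+\psi_j\in X_\e(\EE_j)$. As $\curl u_*=0$,
\begin{equation}\label{pen}
\|\psi_j\|_j^2=-\int\nabla^kw_*\cdot\nabla\overline{\psi_j}.
\end{equation}
Hence $\|\psi_j\|_j$ is bounded. Any weak $H^1$ limit of the $\psi_j$, extended by zero, is curl free in $\R^d$, and so has the form $\nabla^{k-1}\phi$. Outside $\Omega_\e$ the function $\phi$ is a single polynomial. Subtracting it, we have $\phi\in H_0^k(\Omega_\e)$. Since $w_*$ is polyharmonic, the right side of \eqref{pen} tends to $0$. Finally, $T$ is uniformly bounded in the norms $\|\cdot\|_j$, so the $u_*+\psi_j$ are approximate eigenvectors for $\tau$. Lemma \ref{L61} applies.
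\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
Use Lemma \ref{L63} in case (i) and Lemma \ref{L65} in case (ii), noting that $n/p_d=(d-3)/2$. We get a solution $u\ne0$ in $\Omega=\Omega_\e$ that vanishes on $F_\e$ and satisfies
\[
Tu=\tau u,\qquad|\tau|=2^\beta,\qquad\beta>n/p .
\]
Its extension is smooth up to $\partial F_\e\setminus\{0\}$. So $f=u|_{\pO}$ is Lipschitz, and it vanishes on the conical part of $\pO$. By analyticity and self-similarity, $N(u)(x)\ge c|x|^{-\beta}$ near $0$. Thus the real or the imaginary part of $u$ has nontangential maximal function outside $L^p(\pO)$.

The conormal derivative of $u$ is not identically zero on $\partial F_\e\cap\{1\le|x|\le2\}$. Otherwise $u$ would be a solution in $\R^d\setminus\{0\}$ that vanishes on an open set, and so $u=0$. Let $g_0\in C_0^\infty(\R^d\setminus\{0\})$ equal $1$ on $\{1\le|x|\le2\}$, and let $g(x)=g_0(x/\rho)$ with $\rho=2^{-i}$ small. Then $gf=0$, and
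\[
\|[\Lambda,g]f\|_{L^r}=\|g\Lambda f\|_{L^r}\ge c\rho^{-\beta-1+n/r},\qquad\|g\|_{W^{1,q}}\le C\rho^{-1+n/q}.
\]
The ratio is at least $c\rho^{n/p-\beta}$, which is unbounded as $\rho\to0$. Hence \eqref{main} fails for the real or the imaginary part of $f$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Here $A$ is symmetric and H\"older continuous. Then $(D)_2$ and $(R)_2$ hold in bounded Lipschitz domains, with constants that are uniform over small domains of a given Lipschitz character \cite{MT,KS}. The next lemma follows the arguments of \cite{DK,S06} for constant coefficients. We include it because the square function is needed as well.

\begin{lemma}\label{L71}
$(D)_p$ holds for $2\le p\le p_d$. If $m=1$, it holds for $2\le p\le\infty$.
\end{lemma}

\begin{proof}
The shape of the cones does not affect $L^p$ norms. We take $\Gamma(y)$ to consist of the $X$ for which $y$ lies within geodesic distance $\delta(X)$, on $\pO$, of a chosen boundary point nearest to $X$. Let $N_\rho,S_\rho$ be the parts of $N,S$ with $\delta(X)<\rho$, and let $N^\rho,S^\rho$ be the remaining parts. A point $X\in\Gamma(y)$ with $\delta(X)\ge\rho$ lies in $\Gamma(y')$ for a fixed fraction of the $y'\in\Delta(y,\rho)$. Hence, for $s>0$,
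\begin{equation}\label{far}
N^\rho(F)(y)^s\le C\av{N(F)^s}_{\Delta(y,\rho)},\qquad S^\rho(u)(y)^2\le C\av{S(u)^2}_{\Delta(y,\rho)},
\end{equation}
and the same holds for truncated cones.

Let $\Delta=\Delta(x,\rho)$, and suppose that $u=0$ on $K\Delta$, where $K$ is a large constant. Apply $(R)_2$ in coordinate cylinders of size $t\rho$ and integrate in $t$. Then use the Caccioppoli and Sobolev inequalities. This gives
\[
\av{N_\rho(\nabla u)^2}_\Delta^{1/2}\le C\av{|\nabla u|^2}_{\Omega(x,K\rho/2)}^{1/2}\le C\av{|\nabla u|^s}_{\Omega(x,K\rho)}^{1/s},\qquad s=\frac{2d}{d+2}.
\]
Applied on small subballs and combined with \eqref{far}, this is a weak reverse H\"older inequality for $N_\rho(\nabla u)$. After enlarging $K$, Gehring's lemma and Caccioppoli's inequality give $b>2$ with
\begin{equation}\label{loc}
\av{N_\rho(\nabla u)^b}_\Delta^{1/b}\le C\rho^{-1}\av{|u|^2}_{\Omega(x,K\rho)}^{1/2}.
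\end{equation}
For $y\in\Delta$ and $X\in\Gamma(y)$ with $t=\delta(X)<\rho$, \eqref{box} and Poincar\'e's inequality show that
\begin{equation}\label{pt}
\av{|u|^2+t^2|\nabla u|^2}_{B(X,t/2)}^{1/2}\le Ct\,\av{N_{C\rho}(\nabla u)}_{\Delta(y,Ct)} .
\end{equation}
Sum over dyadic $t$. We find that $N_\rho(u)+S_\rho(u)$ is dominated on $\Delta$ by the Riesz potential of order one of $1_{C\Delta}N_{C\rho}(\nabla u)$.

If $d\ge4$, we may assume $b<n$. Fractional integration, \eqref{loc} and \eqref{far} give
\begin{equation}\label{wrh}
\av{(N(u)+S(u))^{\bar p}}_\Delta^{1/\bar p}\le C\av{(N(u)+S(u))^2}_{C\Delta}^{1/2},
\end{equation}
with $1/\bar p=1/b-1/n$, so that $\bar p>p_d$. Shen's real-variable theorem \cite{S05,S06} says that an $L^2$-bounded sublinear operator is bounded on $L^p$ for $2<p<\bar p$, provided it obeys such an inequality whenever the data vanish on a fixed dilate of $\Delta$. This proves $(D)_p$ for $2\le p\le p_d$.

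If $d\le3$, then $b>n$. By \eqref{loc}, the left side of \eqref{pt} is at most
\begin{equation}\label{hol}
C(t/\rho)^\alpha\av{|u|^2}_{\Omega(x,K\rho)}^{1/2}
\end{equation}
for some $\alpha>0$. For $m=1$ the same bound holds in all dimensions by the De Giorgi--Nash theory. It gives \eqref{wrh} for every $\bar p$, and hence $(D)_p$ for $2\le p<\infty$.

For $p=\infty$ in these two cases, let $|f|\le1$ and fix $\Delta$. Write $f=\sum_{j\ge0}f_j$, where $|f_j|\le1$, $f_j$ is supported in $2^{j+1}K\Delta$, and $f_j=0$ on $2^{j-1}K\Delta$ for $j\ge1$. By $(D)_2$, the corresponding solutions satisfy $\av{|u_j|^2}_{\Omega(x,2^jK\rho)}\le C$. Use $(D)_2$ for $u_0$, and \eqref{hol} at scale $2^{j-1}\rho$ for the other $u_j$. Summing a geometric series, we get
\[
\av{|u|^2}_{\Omega(x,\rho/2)}+\rho^{-n}\int_{\Omega(x,\rho/2)}|\nabla u|^2\delta\le C .
\]
Together with interior estimates, this is $(D)_\infty$.
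\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
The sufficiency follows from Theorem \ref{T2}, $(R)_2$ and Lemma \ref{L71}.

For the necessity, Theorem \ref{T4} shows that $p\le p_d$ when all $m$ are allowed. To see that $r\le2$, take the Laplacian in a domain that coincides near $0$ with a wedge of angle $\vartheta\in(\pi,2\pi)$. Let $f\ge0$ be a nonzero Lipschitz function vanishing near $0$. Let $g=1$ near $0$, with $gf=0$. By the comparison principle, $[\Lambda,g]f=-g\Lambda f$ is comparable near $0$ to $\varrho^{\pi/\vartheta-1}$, where $\varrho$ is the distance to the edge. If $r>2$ and $\vartheta$ is close to $2\pi$, this function is not in $L^r(\pO)$. The remaining conditions, $r'\le p_d$ and $p\ge2$, follow from these two by \eqref{dual}.
\end{proof}

\end{document}
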